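\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}{\,\lrcorner\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newenvironment{pf}{\par\noindent{\sc Proof.}}{\hfill$\Box$\par\medskip}

\newtheorem{ede}{Definition}[section]
\newtheorem{epr}[ede]{Proposition}
\newtheorem{ath}[ede]{Theorem}
\newtheorem{elem}[ede]{Lemma}

\title[Nearly K\"ahler Structures on Sphere Bundles]{Nearly K\"ahler Structures on Two--Sphere Bundles over the Four--Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

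\begin{abstract}
We show that every $S^2$--bundle over $S^4$ whose second Chern number is divisible by $8$ carries infinitely many strict nearly K\"ahler structures. We also obtain infinitely many pairs of nearly K\"ahler $6$--manifolds which are homotopy equivalent but not homeomorphic. The metrics come from the unit Killing vector field of $S^3\times S^3$ by a surgery along pseudoholomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

An almost Hermitian manifold is called nearly K\"ahler (NK for short) if the tensor $\nabla J$ is totally skew--symmetric. By a theorem of Nagy \cite{Nagy}, complete strict NK manifolds are built from homogeneous spaces, twistor spaces and manifolds of dimension $6$. The last class is the least understood. Its members are Einstein of positive scalar curvature \cite{Gray}, and they are the links of the cones with holonomy contained in $G_2$ \cite{Baer}. The basic problem is to decide which compact $6$--manifolds carry such a structure.

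The homogeneous examples are
$$S^6,\quad S^3\times S^3,\quad \CP^3,\quad F(1,2),$$
see \cite{Butruille}. Foscolo and Haskins \cite{FH} found inhomogeneous structures on the first two. Very recently Zhou \cite{Zhou} constructed infinitely many NK structures on $S^2\times S^4$. He also outlined further families, all with $b_2\ge3$ or $b_3>0$.

Consider the simply connected spin $6$--manifolds with the integral homology of $\CP^3$. By a theorem of Wall \cite{Wall} they are classified by the two integers $x^3$ and $p_1x$, up to a common sign, where $x$ generates $H^2$. Those with $p_1=4x^2$ are the $S^2$--bundles over $S^4$, that is, the manifolds
$$P_N=\mathbb P(E),\qquad E\to S^4\ \text{an $\SU(2)$--bundle with}\ |c_2(E)|=N .$$
For these $x^3=\pm N$. To our knowledge the only members of Wall's family known to be NK are $P_0=S^2\times S^4$ and the twistor space $P_1=\CP^3$. For $N\ge2$ we know of no Einstein metric on $P_N$ in the literature.

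Our starting point is the paper \cite{MNS} of Moroianu, Nagy and Semmelmann. They looked for new examples among NK manifolds with a unit Killing vector field, and proved that up to coverings $S^3\times S^3$ is the only complete one. In the present paper the unit Killing field is only approximate, is only defined up to sign, and degenerates along surfaces in its orbit space. Along some of these surfaces we glue in Taub--NUT spaces. This surgery, and the spheres along which we perform it, are due to Zhou. Along the others we glue in the double cover of the Atiyah--Hitchin manifold. The use of such dihedral pieces goes back to Sen \cite{Sen}, and was made rigorous for the K3 surface by Foscolo \cite{Foscolo}. From Joyce \cite{Joyce} we borrow the device of solving the $G_2$ equations modulo terms which vanish {\em a posteriori}.

After setting up the equations in Section 2, we study in Section 3 the unit Killing field of $S^3\times S^3$ and the surfaces along which it may degenerate. Section 4 recalls the local models. In Section 5 we prove a surgery theorem, in which the Taub--NUT surfaces may have any genus and no continuous symmetry is required. Section 6 produces data for this theorem out of the fundamental groups of prism manifolds. In the last section we express Wall's invariants through linking numbers and obtain the main result.

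\begin{ath}\label{main}
\begin{enumerate}
\item For every $N$ divisible by $8$, the manifold $P_N$ carries infinitely many pairwise non--homothetic strict nearly K\"ahler structures.
\item For infinitely many such $N$, the same holds for a manifold which is homotopy equivalent but not homeomorphic to $P_N$.
\end{enumerate}
\end{ath}

The remaining values of $N$ are left open. In particular, our construction always gives an even $x^3$, so it says nothing about exotic complex projective spaces.

\section{Nearly K\"ahler Manifolds and Their Cones}

From now on an NK structure on $M^6$ is an $\SU(3)$--structure $(\omega,\psi_++i\psi_-)$ with
$$d\omega=3\psi_+,\qquad d\psi_-=-2\omega^2 .$$
Its metric satisfies $\Ric=5g$. For a positive $3$--form $\varphi$ in dimension $7$ we put $\Theta(\varphi)=*_\varphi\varphi$. The form $\varphi=t^2dt\wedge\omega+t^3\psi_+$ on $\R_+\times M$ then satisfies
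$$\varphi=\tfrac13d(t^3\omega),\qquad\Theta(\varphi)=-\tfrac14d(t^4\psi_-).$$
Conversely, the link of a torsion--free $G_2$--cone is NK \cite{Baer}.

Let $M$ be compact and connected. A form on $\R_+\times M$ has {\it weight} $s$ if the Lie derivative along $t\partial_t$ multiplies it by $s$. Unless stated otherwise, $p$--forms have weight $p$. A closed form of weight $s\neq0$ equals $d(t^sa)$ for a unique form $a$ on $M$. Norms are taken on $t=1$, and $L^2$--norms refer to the volume normalized to have mass one.

\begin{elem}\label{cone}
A torsion--free $G_2$--structure of weight $3$ on $\R_+\times M$ is the cone over an NK structure on $M$.
\end{elem}
\begin{pf}
The Laplacian on functions of weight $-5$ is an elliptic operator on $M$ adjoint to the Laplacian on functions of weight $0$. The latter kills constants, so there is a positive harmonic function $b^{-5}$ with $b$ of weight $1$. Since the metric is Ricci--flat, Colding's formula \cite{Colding} gives
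$$\mathrm{div}\big(b^{-10}\nabla|\nabla b|^2\big)=\tfrac12b^{-12}\,|\mathrm{Hess}_0\,b^2|^2 .$$
The function $|\nabla b|^2$ has weight $0$, so it is constant by the maximum principle. Hence $\mathrm{Hess}_0\,b^2=0$ and the metric is a cone over a level set of $b$. Such a level set is a graph over $M$.
\end{pf}

Suppose that we are given a $2$--form $\omega_0$ and a $3$--form $\rho_0$ on $M$. Put
$$\varphi_0=\tfrac13d(t^3\omega_0),\qquad\psi_0=-\tfrac14d(t^4\rho_0),\qquad\sigma_0=-\tfrac14d\rho_0,$$
and assume that $\varphi_0$ is positive. Our unknown is $U=(u,v,f,V,c)$, where $u$ is a closed $3$--form, $v$ a closed $4$--form, $f$ a function, $V$ a $1$--form and $c$ a constant. The equation to be solved is
\begin{equation}\label{eq}
E(U):=\Theta(\varphi_0+u)-\psi_0-v-f\psi_0-V\wedge\varphi_0-c\,t^4\sigma_0=0 .
\end{equation}
The derivative of $\Theta$ at $\varphi_0$ is $u\mapsto-*u+\frac73*\pi_1u+2*\pi_7u$, see \cite{Joyce}. We write the last two terms as $f_u\Theta(\varphi_0)+V_u\wedge\varphi_0$. The derivative of $E$ at a point $U'$, in the direction $(u,v,f_u,V_u,c)$, is then
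\begin{equation}\label{lin}
-(Tu+v+c\,t^4\sigma_0),\qquad |T-*|\le C\big(|\Theta(\varphi_0)-\psi_0|+|u'|\big).
\end{equation}

In what follows a compact group acts on $M$, and all tensors and all spectra are understood to be invariant.

\begin{ede}
A metric on $M$ has {\em gap} $\gamma>0$ if
\begin{enumerate}
\item its non--zero eigenvalues on functions are at least $\gamma$;
\item no eigenvalue on coexact $1$--forms lies within $\gamma$ of $4$;
\item at most one eigenvalue on coexact $2$--forms, counted with multiplicity, lies within $\gamma$ of $12$.
\end{enumerate}
\end{ede}

\begin{elem}\label{hodge}
For every $\gamma$ there are $\kappa,C>0$ with the following property. Assume that $|\Theta(\varphi_0)-\psi_0|\le\kappa$, and that the metric of $\varphi_0$ is $\kappa$--close in $C^0$ to the cone over a metric with gap $\gamma$.
\begin{enumerate}
\item If $|T-*|\le\kappa$, then $(u,v,c)\mapsto Tu+v+c\,t^4\sigma_0$ has a right inverse of norm at most $C$ in $L^2$.
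\item If $U$ is a smooth solution of (\ref{eq}) with $|u|\le\kappa$, then $\varphi_0+u$ is torsion--free.
\end{enumerate}
\end{elem}
\begin{pf}
Here $*$ denotes the Hodge operator of the cone. Let $a$ be a $p$--form on $M$ and let $\chi$ be a $(6-p)$--form of weight $s'=s+5-2p\ne0$. By Stokes' theorem, $*d(t^sa)-\chi$ is closed if and only if
\begin{equation}\label{weak}
\int_M\la da,da'\ra-ss'\la a,a'\ra=\int_M\la d(t^{-s'}a'),*\chi\ra\qquad\text{for all $p$--forms }a'.
\end{equation}
Suppose that $ss'>0$ stays away from the coexact spectrum. Then the spectral theorem gives a unique solution, and $\|a\|+\|da\|\le C\|\chi\|$.

(1) Take $p=2$ and $s=3$, so that $ss'=12$. The form $*\varphi_0$ is $C\kappa$--close to the closed form $\psi_0$. By (\ref{weak}), the exceptional eigenvalue near $12$ must then exist, and it has an eigenform $a_0$ with $\|a_0-\omega_0\|\le C\kappa$. For $\chi=t^4\sigma_0$ and $a'=a_0$, the right side of (\ref{weak}) is $-4\int a_0\wedge\sigma_0$, which is close to $-12$. Given any $\chi$, we can therefore choose $c$ so that $\chi-c\,t^4\sigma_0$ pairs to zero with $a_0$. We then solve (\ref{weak}) on the orthogonal complement of $a_0$. This proves the claim for $T=*$, and a Neumann series gives the general case.

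(2) Put $\varphi=\varphi_0+u$, $A=df+4c\,dt/t$ and $B=dV$. Then
$$d\Theta(\varphi)=A\wedge\psi_0+B\wedge\varphi_0 .$$
Since $\varphi$ is closed, the $\Lambda^5_7$--part of $d\Theta(\varphi)$ vanishes \cite{Bryant}. Up to errors bounded by $C\kappa(|A|+|B|)$, it follows that $\pi_7B$ is a fixed non--zero multiple of $A\ip\varphi$. Up to the same errors,
$$*A=c_1B\wedge\psi_0,\qquad *B=c_2B\wedge\varphi_0+c_3A\wedge\psi_0,$$
with universal constants $c_i$. The right sides are closed. Since $B=d(ta)$ for a $1$--form $a$, equation (\ref{weak}) with $ss'=4$ gives $\|B\|\le C\kappa(\|A\|+\|B\|)$. Likewise, for every function $h$,
$$\Big|\int_M\la df,dh\ra-20\,c\,h\Big|\le C\kappa(\|A\|+\|B\|)(\|h\|+\|dh\|).$$
Taking $h=1$ and $h=f-\int f$ we get $\|A\|\le C\kappa(\|A\|+\|B\|)$. Thus $A=B=0$ when $\kappa$ is small.
\end{pf}

\section{The Unit Killing Field and Its Horizontal Curves}

We regard $S^3$ as the group of unit quaternions and put $H=S^3\times S^3$, with points $(z_1,z_2)$. Let $\alpha_l$ and $\beta_l$ be the components of $z_1^{-1}dz_1$ and $z_2^{-1}dz_2$. The homogeneous NK structure is
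\begin{equation}\label{H}
\omega=\tfrac{2}{3\sqrt3}\sum\alpha_l\wedge\beta_l,\qquad
\psi_++i\psi_-=\tfrac{8i}{27}\bigwedge_{l=1}^3(\alpha_l+e^{2\pi i/3}\beta_l),
\end{equation}
with metric $\frac49\sum(\alpha_l^2-\alpha_l\beta_l+\beta_l^2)$. It is preserved by the action of $\SU(2)^3$ given by
$$(g,h,u)(z_1,z_2)=(gz_1u^{-1},hz_2u^{-1}),$$
and this action yields all Killing fields.

The circle $(1,1,e^{\qi s})$ acts freely, with orbits of length $4\pi/3$. Let $\xi$ be its unit generator and $\zeta=\xi^\flat$. The orbit space is $Y=S^2\times S^3$, with coordinates
$$\nu=z_1\qi z_1^{-1},\qquad b=z_2z_1^{-1}.$$
The elements $(g,h,1)$ preserve $\xi$ and are called {\it even}. The elements $(g,h,\qj)$ reverse $\xi$ and are called {\it odd}. They act on $Y$ by
$$(\nu,b)\mapsto(\pm g\nu g^{-1},\,hbg^{-1}),$$
with the sign $-$ in the odd case. They act by differentials on $\nu^*TS^2$. The circle bundle of $(\nu^*TS^2)^k$ is $H/\Z_{2k}$, and the induced action on it preserves the NK structure.

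Let $G$ be a finite group acting on $Y$ by such maps. A tensor on $H$ is {\it invariant} if it is preserved by the circle and by $G$.

\begin{elem}\label{specH}
If there is no invariant Killing field other than $0$, then $H$ has a positive gap.
\end{elem}
\begin{pf}
Since $\Ric=5g$, the eigenvalues on coclosed $1$--forms are at least $10$, with equality only for Killing fields. It remains to show that an invariant coclosed $2$--form $a$ with $\Delta a=12a$ is a multiple of $\omega$.

By (\ref{weak}), $u=d(t^3a)$ is closed and coclosed. Its components in $\Lambda^3_1$ and $\Lambda^3_7$ are a harmonic function and a harmonic vector field, with norms independent of $t$. By Bochner's formula both are parallel. So the second one vanishes, and after subtracting a multiple of $\omega$ from $a$ we have $u\in\Lambda^3_{27}$. The trace--free symmetric tensor $h$ corresponding to $u$ is divergence--free and lies in the kernel of the Lichnerowicz Laplacian.

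Now $\nabla(t\partial_t)$ is the identity and the curvature annihilates $\partial_t$. Hence $W=h(t\partial_t)$ is harmonic and divergence--free, and $\la W,t\partial_t\ra$ is a harmonic function of weight $2$. Its restriction to $H$ has eigenvalue $14$. But the eigenvalues of $H$ on functions are Casimir numbers $\frac32\sum l_i(l_i+2)$, so this function vanishes. Thus $W$ is a coclosed field on $H$ with eigenvalue $2\cdot5=10$. It is an invariant Killing field, so $W=0$.

The equality $h(\partial_t)=0$ implies that $a$ is primitive of type $(1,1)$. By \cite{MS}, $H$ has no non--zero coclosed primitive $(1,1)$--form with eigenvalue $12$.
\end{pf}

A {\it horizontal curve} is a closed embedded surface $S\subset Y$, not necessarily connected, on which the basic forms $\xi\ip\omega$ and $\xi\ip\psi_-$ vanish. Since $d(\xi\ip\omega)=-3\xi\ip\psi_+$, this means that the horizontal lifts of the tangent planes of $S$ are complex lines. They give $S$ a metric and an orientation, with area form $\tau$. A form on a $G$--invariant curve is {\it twisted} if it is preserved by the even and reversed by the odd elements of $G$. The curve is {\it nondegenerate} if $12$ is not an eigenvalue of its Laplacian on twisted functions.

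\begin{elem}\label{jacobi}
Let $\mu$ and $\vartheta$ be a twisted $1$--form and a twisted $2$--form on a nondegenerate horizontal curve $\Sigma$. Then there is an invariant vector field $W$ on $H$ such that $\xi\ip L_W\omega$ and $\xi\ip L_W\psi_-$ restrict to $\mu$ and $\vartheta$.
\end{elem}
\begin{pf}
Take $W$ horizontal and normal to $\Sigma$. Along $\Sigma$ it is determined by the function $h=\omega(\xi,W)$ and the $1$--form $A=\psi_+(\xi,W,\cdot)|_\Sigma$, both arbitrary. We have $\psi_-(\xi,W,\cdot)|_\Sigma=*A$ and $d(\xi\ip\psi_-)=4(\xi\ip\omega)\wedge\omega$. By Cartan's formula the equations are
$$dh-3A=\mu,\qquad d*A+4h\tau=\vartheta .$$
Eliminating $A$ leaves $(12h-\Delta h)\tau=3\vartheta+d*\mu$, which is solvable.
\end{pf}

Two kinds of horizontal curves will be used. The first, found in \cite{Zhou}, are the spheres
$$\Sigma_\pm(c)=\{(\nu,c\,e^{\pm\pi\nu/6})\ |\ \nu\in S^2\},\qquad c\in S^3 .$$
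We call $c$ the {\it centre}. On the $3$--sphere $z_2=cz_1e^{\qi s}$, formula (\ref{H}) gives
$$\xi\ip\omega=0,\qquad\psi_-=\tfrac8{27}(1-2\cos2s)\,\alpha_{123},\qquad\omega=\mp\tfrac{4}{3\sqrt3}\sin2s\ \alpha_{23}.$$
So $\Sigma_\pm(c)$ are horizontal curves, and they represent opposite generators of $H_2(Y)$. They are round spheres of curvature $6$. Their eigenfunctions with eigenvalue $12$ are therefore the linear functions of $\nu$. An even element $\gamma$ maps $\Sigma_\pm(c)$ to $\Sigma_\pm(\gamma c)$, and an odd one maps it to $\Sigma_\mp(\gamma c)$. Two distinct spheres of the same sign are disjoint, while
\begin{equation}\label{meet}
\Sigma_+(c)\cap\Sigma_-(c')\neq\emptyset\iff\la c,c'\ra=\tfrac12 .
\end{equation}

The second kind are tori. If $g$ and $h$ are imaginary, then $\sigma=(g,h,\qj)$ is an involution, which we call a {\it half--turn}. It fixes a great circle $C_\sigma\subset S^3$, and its fixed set in $Y$ is
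$$O_\sigma=\{\nu\perp g\}\times C_\sigma .$$

\begin{elem}\label{torus}
$O_\sigma$ is a flat horizontal curve. The number $12$ is not an eigenvalue of the Laplacian on sections of any non--orientable real line bundle over $O_\sigma$.
\end{elem}
\begin{pf}
The fixed set of $\sigma$ in $H$ is a torus $\{(z_1e^{\qj s},z_2e^{\qj s'})\}$. It is $J$--invariant and orthogonal to $\xi$, and it covers $O_\sigma$ twice. Its metric is $\frac49(ds^2-ds\,ds'+ds'^2)$. Sections of a real line bundle lift to combinations of $e^{i(ls+l's')}$ with $l,l'\in\frac12\Z$, and the eigenvalues are $3(l^2+ll'+l'^2)$. The value $12$ occurs only for $\pm(l,l')=(2,0)$, $(0,2)$ and $(2,-2)$. These exponentials are single--valued on $O_\sigma$.
\end{pf}

\section{The Local Models}

Let $y\in\R^3$ and $h=1+m/(2|y|)$. Let $\theta$ be a connection of period $2\pi$ on the circle bundle of degree $m$ over $\R^3\setminus0$, with $d\theta=-*dh$. Where $h>0$, the forms
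$$\omega_a=\theta\wedge dy_a+h\,dy_b\wedge dy_c\qquad(a,b,c\ \text{cyclic})$$
define a hyperk\"ahler structure. We call $m$ the {\it charge}. We need three such spaces.

For $m=0$ we have the flat space $X_0=S^1\times\R^3$. For $m=1$, adding one point gives the Taub--NUT space $X_+\cong\R^4$.

The third space $X_-$ is the simply connected double cover of the Atiyah--Hitchin manifold, see \cite{AH,Foscolo}. Its end is the quotient of the model with $m=-2$ by an involution which reverses $y$ and $\theta$. The two hyperk\"ahler structures agree up to terms which decay exponentially with all derivatives. The manifold $X_-$ is the total space of a plane bundle with Euler number $\pm4$ over a $2$--sphere, called the {\it bolt}. The deck transformation $\iota$ preserves the forms $\omega_a$. It is antipodal on the bolt, and it rotates the circles of the end by $\pi$.

By \cite{Hitchin} (see also \cite{HHM}), the space of $L^2$ harmonic forms on each of $X_\pm$ is spanned by one anti--self--dual form $\varpi$. On $X_+$ it is $d(\theta/h)$, of size $|y|^{-2}$. On $X_-$ it decays exponentially, and $\iota^*\varpi=-\varpi$.

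On all three spaces $\SU(2)$ acts isometrically and rotates the forms $\omega_a$. Let $K_a$ be its generators, normalized by $L_{K_b}\omega_c=\omega_a$. Then
$$\lambda_a=\tfrac12(K_b\ip\omega_c-K_c\ip\omega_b)$$
are equivariant primitives of the $\omega_a$. Written in terms of $y$ and $\theta$, the forms $\lambda_a$ of $X_\pm$ differ from those of $X_0$ by $O(1)$.

Let $R\ge1$ be an invariant function on $X=X_\pm$ equal to $|y|$ at infinity, and let $D=d+d^*$.

\begin{elem}\label{alf}
\begin{enumerate}
\item Compactly supported forms on $X$ satisfy
$$\|\beta\|\le C\big(\|R\,D\beta\|+|(\beta,\varpi)|\big).$$
\item For $\frac12<s<\frac32$ the operator $D$ has a bounded right inverse $Q:R^sL^2\to R^{s+1}L^2$ which commutes with isometries. On $X_-$ it is defined only on forms orthogonal to $\varpi$. If moreover $\nabla^l\chi=O(R^{s-3/2-l})$ for all $l$, then $\nabla^lQ\chi=O(R^{s-1/2-l})$ for all $l$.
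\end{enumerate}
\end{elem}
\begin{pf}
Let $s=0$ or $\frac12<s<\frac32$. Homogeneous solutions of $D\beta=0$ on $\R^3\setminus0$ have harmonic coefficients, hence integer degree. Since $s+\frac32\notin\Z$, the Mellin transform gives
$$\|R^s\beta\|\le C\|R^{s+1}D\beta\|$$
for forms with compact support in $\R^3\setminus0$.

On $X$ the curvature is $O(R^{-3})$, so the Weitzenb\"ock formula yields
$$\|R^{s+1}\nabla\beta\|\le C\big(\|R^{s+1}D\beta\|+\|R^s\beta\|\big).$$
On circle--invariant forms on the end, $D$ differs from two copies of the flat operator by $O(R^{-1})\nabla+O(R^{-2})$. On forms with zero average over the circles, the Poincar\'e inequality gives $\|R^s\beta\|\le C\|R^s\nabla\beta\|$. Hence the flat estimate persists outside a compact set. By Rellich's lemma we obtain
$$\|R^s\beta\|\le C\big(\|R^{s+1}D\beta\|+|(\beta,\varpi)|\big),$$
and the last term can be dropped if $R^s\varpi\notin L^2$. This gives (1), and by duality the existence of $Q$. We take for $Q\chi$ the solution of least norm.

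The pointwise bounds are interior elliptic estimates. Indeed, balls of radius comparable to $R$ have bounded geometry after unwrapping the circle and rescaling by $R^{-1}$.
\end{pf}

\section{The Surgery}

Along a horizontal curve $S$, a unit $(1,0)$--form $e$ on $S$ determines normal coordinates $y$ in which
\begin{equation}\label{product}
\omega=\tau+\omega_1,\qquad\psi_++i\psi_-=e\wedge(\omega_2+i\omega_3).
\end{equation}
Here the $\omega_a$ are the forms of $X_0$, with $\theta=\zeta$. We use $y$ to orient the normal bundle, and we put $r=|y|$. The {\it charge} along $S$ of a line bundle on $Y\setminus S$ is its degree on a small normal sphere.

Let $\sigma=(g,h,\qj)$ be a half--turn. The function $\la\nu,g\ra$ and the component of $b$ orthogonal to $C_\sigma$ define, after normalization, a map $Y\setminus O_\sigma\to S^2$. We denote by $L_\sigma$ the pull--back of $TS^2$, oriented so as to have charge $-2$.

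{\it Surgery data} consist of the following.
\begin{enumerate}
\item[(S1)] A finite group $G$ acting on $Y$ as in Section 3, not necessarily effectively, without non--zero invariant Killing fields.
\item[(S2)] A normal subgroup $\Gamma$ whose only non--trivial elements with fixed points in $Y$ are half--turns. We write $O$ for the union of their tori $O_\sigma$.
\item[(S3)] A nondegenerate $G$--invariant horizontal curve $\Sigma$, disjoint from $O$.
\item[(S4)] A Hermitian line bundle $L$ on $Y^\circ=Y\setminus(\Sigma\cup O)$, with charge $1$ along $\Sigma$ and $-2$ along $O$. The group $G$ acts on $L$, with odd elements acting antilinearly.
\end{enumerate}
The bundle $L\otimes L_\sigma^{-1}$ extends over $O_\sigma$, where the fixed points of $\sigma$ form a real line bundle $\ell$. We require:
\begin{enumerate}
\item[(S5)] The bundle $\ell$ is non--orientable on every $O_\sigma$.
\end{enumerate}

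Let $\e=1/(3k)$. Consider the circle bundle of $L\otimes(\nu^*TS^2)^k$ over $Y^\circ$, with fibres of length $2\pi\e$. It carries the connection $\zeta+\e\theta_L$, where $\theta_L$ is a $G$--invariant connection on $L$.

We choose $\theta_L$ to have the standard curvature on small normal balls of $S=\Sigma\cup O$. Consider the isomorphisms between the restrictions of $L$ to these balls and the models of Section 4, covering the coordinates $y$. They form a principal $T^2$--bundle over $\Sigma$. Over $O$ we require them to intertwine the involutions, and they form a principal $\SO(2)\times\{1,\iota\}$--bundle. The real line bundle associated with the factor $\{1,\iota\}$ is $\ell$. We fix invariant connections on these bundles inducing the Levi--Civita connection of $S$, and we take $\theta_L$ to be the associated connection near $S$.

Now divide by $\Gamma$ and glue in the associated bundles of large balls in $\e X_+$ over $\Sigma/\Gamma$, and in $\e X_-$ over $O/\Gamma$. We call these bundles the {\it tubes}. Their connections include the restriction $\zeta_S$ of $\zeta$ to $S$. The result is a closed $6$--manifold $M_k$ on which $G$ acts.

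\begin{ath}\label{surgery}
For any surgery data and all large $k$, the manifold $M_k$ carries an NK structure. Its volume tends to $0$ as $k\to\infty$.
\end{ath}

The proof occupies the rest of this section. Let $w$ be a smooth invariant function on $M_k$, comparable to $\e+r$ in the tubes and to $1$ elsewhere. A form on $M_k$ is {\it admissible} if it is $G$--invariant, and circle--invariant outside the tubes around $O$.

In a tube, after splitting by the connection, an admissible form is locally a map from $S$ to forms on $\e X$. Near $\Sigma$ this description does not depend on the gauge of the circle bundle. We write $\alpha=O(\e^aw^s)$ if all derivatives $w^l\nabla_X^l\partial_S^j\alpha$ in the tubes, and all derivatives elsewhere, are bounded by multiples of $\e^aw^s$, uniformly in $k$. For such a form, the part with zero average over the circles decays faster than any power of $\e/w$. We use the same notation on $H$, with $r$ in place of $w$.

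An invariant form $\alpha$ on $H$ can be {\it transplanted} to the region $r\gg\e$ of $M_k$, by replacing $\zeta$ with $\zeta+\e\theta_L$. This operation commutes with $d$ up to the term
\begin{equation}\label{transplant}
\e\,d\theta_L\wedge(\xi\ip\alpha)=O(\e r^{-2})\cdot\alpha .
\end{equation}

\begin{elem}\label{approx}
There are admissible forms $\omega_0,\rho_0$ on $M_k$ with $E(0)=O(\e^{5/12}w^{-1/4})$. Up to $O(\e^{1/4})$, the form $\varphi_0$ agrees with the cone over the model (\ref{product}) with fibre $\e X_\pm$ for $w\le2\e^{1/4}$. It agrees to the same order with the transplanted cone over $H$ for $w\ge\e^{3/4}$.
\end{elem}
\begin{pf}
Extend the forms $\lambda_a$ of $\e X_\pm$ to the tubes by means of the connection, and put $\Lambda=\lambda_2+i\lambda_3$. These forms are $O(w)$. Define
$$\omega^{\rm in}=\tau+d\lambda_1-3\,\re(e\wedge\Lambda),\qquad
\rho^{\rm in}=-d\,\im(e\wedge\Lambda)-4\tau\wedge\lambda_1-2\lambda_1\wedge d\lambda_1 .$$
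Then $\omega^{\rm in}$, $\frac13d\omega^{\rm in}$, $\rho^{\rm in}$ and $-\frac14d\rho^{\rm in}$ agree up to $O(w)$ with the forms $\omega$, $\psi_+$, $\psi_-$ and $\frac12\omega^2$ of (\ref{product}).

The same formulas for $X_0$ define forms $\omega^\flat,\rho^\flat$ on $H$ near the preimage of $S$. The difference $\omega-\omega^\flat$ and its differential vanish for $r=0$. The radial homotopy formula therefore gives $\omega-\omega^\flat=d\beta+\beta'$ with $\beta,\beta'=O(r^2)$. Cutting off $\beta$ and $\beta'$, we make $\omega$ equal to $\omega^\flat$ for $r\le2\e^{1/3}$ and leave it unchanged for $r\ge3\e^{1/3}$. This changes $\omega$ and $d\omega$ by $O(r)$.

The transplant of $\omega^\flat$ differs from $\omega^{\rm in}$ by $O(\e/r)$. We interpolate between them on $\e^{1/3}\le r\le2\e^{1/3}$ to obtain $\omega_0$, and we construct $\rho_0$ in the same way. By (\ref{transplant}), $E(0)=O(\min(w,\e w^{-2}))$, and the claims follow.
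\end{pf}

\begin{elem}\label{step}
Let $\delta=\frac1{10}$. For every admissible $4$--form $\chi=O(w^{-1/4})$ on the cone there is an admissible $\dot U=O(\e^{-\delta/2}w^{-1/4})$ with
$$DE_0(\dot U)+\chi=O(\e^{\delta/4}w^{-1/4}).$$
\end{elem}
\begin{pf}
By (\ref{lin}), we have to solve $*u+v+c\,t^4\sigma_0=\chi$ approximately. We proceed in three steps.

{\it The form $\varpi$ near $O$.} The connection of the tube around $O$ is flat. So $\e^2\varpi$ extends to a closed $\ell$--valued form on the tube, which is bounded and decays exponentially in $w/\e$. The fibrewise projection of $\chi$ to $\varpi$ has the form $\chi'\wedge\e^2\varpi$. Here $\chi'=O(\e^{-1/4})$ is an $\ell$--valued $2$--form of weight $4$ on $\R_+\times O$. Try
$$u=d(t^3h)\wedge\e^2\varpi,\qquad v=d(t^4\beta)\wedge\e^2\varpi .$$
The equation becomes $-*d(t^3h)+d(t^4\beta)=\chi'$ on $\R_+\times O$. Applying $d$ prescribes $(\Delta-12)h$, so it is solvable by (S5) and Lemma \ref{torus}. Cutting off the primitives at $w\approx\e^{1/4}$ leaves an error $O(\e^{1/4}w^{-1/4})$.

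Up to errors smaller than any power of $\e$, we may now write $\chi=\chi_1+\chi_2$ as follows. The form $\chi_1$ is supported in $w\le2\sqrt\e$, and is fibrewise orthogonal to $\varpi$ near $O$. The form $\chi_2$ is circle--invariant and supported in $w\ge\sqrt\e$.

{\it The inner part.} Expand $\chi_1$ in a coframe of $\R_+\times S$, and apply Lemma \ref{alf}(2) with $s=\frac54-\delta$ to each coefficient. This gives
$$\chi_1=*d_X\eta+d_X\eta',\qquad\eta,\eta'=O(\e^{\delta/2}w^{3/4-\delta}),$$
where $d_X$ is the fibrewise differential and $*$ belongs to the model. Since $Q$ is linear and equivariant, $\eta$ and $\eta'$ are admissible and their derivatives along $S$ obey the same bounds.

Cut off $\eta$ and $\eta'$ at $w\approx\e^{1/4}$, and let $u,v$ be their differentials. The cutoff costs $O(\e^{\delta/4}w^{-1/4})$. Replacing $d_X$ by $d$, and the model by $\varphi_0$, costs $O(\e^{1/4-\delta/2}w^{-1/4})$.

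{\it The outer part.} Regard $\e^{\delta/2}\chi_2$ as an invariant form over $H$. It is $O(r^{\delta-1/4})$. By Lemmas \ref{specH} and \ref{hodge} we can solve
$$*d\eta+d\eta'+\tfrac c2t^4\omega^2=\e^{\delta/2}\chi_2$$
on the cone over $H$. Using the Hodge decomposition of $H$, we may take $\eta$ and $\eta'$ to depend on the right side through pseudodifferential operators of order $-1$. Indeed, an exact part $t^sd\alpha$ of a primitive can be replaced by $-st^{s-1}dt\wedge\alpha$.

In codimension $3$, and for $0<|s|<1$, the functions which are $O(r^s)$ in our sense are, modulo smooth ones, the conormal distributions with symbols of order $-3-s$. Pseudodifferential operators act on these classes in the expected way \cite[\S18.2]{Hormander}. Hence each of $\eta,\eta'$ is the sum of a smooth form and a form $O(r^{\delta+3/4})$, with uniform bounds.

Consider the restrictions of $\xi\ip\eta$ and $\xi\ip\eta'$ to $\R_+\times S$. Over $O$ they vanish, because the half--turns reverse them. Over $\Sigma$ we first remove their $dt$--components by adding exact forms to $\eta$ and $\eta'$. We then remove the rest by adding
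$$\big(\tfrac13t^3L_W\omega,\ -\tfrac14t^4L_W\psi_-\big),$$
with $W$ given by Lemma \ref{jacobi}. This last term comes from an infinitesimal diffeomorphism. Taken with $f=V=0$, it lies in the kernel of the linearization of $E$ on $H$.

The pull--back of $\eta$ to the locus $r=0$ is now basic, so it comes from a form $\eta_S$ on $\R_+\times S$. By the radial homotopy formula, after one more exact modification,
$$\eta=\eta_S+\tilde\eta\quad\text{near }S,\qquad\tilde\eta=O(r^{\delta+3/4}).$$
The same holds for $\eta'$. The form $\eta_S$ makes sense on the whole tube in $M_k$. We cut off $\tilde\eta$, $\tilde\eta'$, $f$ and $V$ at $r\approx\e^{3/4}$, transplant them, and multiply everything by $\e^{-\delta/2}$.

For $w\le2\e^{3/4}$, all terms of the equation are $O(\e^{-\delta/2}w^{\delta-1/4})=O(\e^{\delta/4}w^{-1/4})$. Elsewhere the error is $O(\e^{1/4-\delta/2}w^{-1/4})$, by (\ref{transplant}) and Lemma \ref{approx}.
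\end{pf}

Starting from $U=0$, we apply Lemma \ref{step} repeatedly to the error $E(U)$. At every stage
$$U=O(\e^{5/12-\delta/2}w^{-1/4})=O(\e^{1/6-\delta/2}).$$
Since $E(U+\dot U)=E(U)+DE_0(\dot U)+O(\e^{1/6-\delta/2})\dot U$, each step improves the error by a factor $O(\e^{\delta/4}+\e^{1/6-\delta})=O(\e^{1/40})$. Thus for every $j$ there is an admissible $U_j$ with
\begin{equation}\label{formal}
U_j=O(\e^{1/10}),\qquad E(U_j)=O(\e^j).
\end{equation}

In order to apply Lemma \ref{hodge} we need a metric with a uniform gap. Fix a small $r_0$. On $r\le r_0$, let $g_k$ be the bundle metric on $M_k$ defined by the metric of $S$, the fibres $\e X_\pm$ and the connection. On $r\ge2r_0$, let it be the transplanted metric of $H$. In between we interpolate. For large $k$, the cone over $g_k$ is $Cr_0$--close in $C^0$ to the metric of $\varphi_0$.

\begin{epr}\label{gap}
There is $\gamma>0$, independent of $r_0$, such that $g_k$ has gap $\gamma$ on $G$--invariant forms whenever $r_0$ is small and $k\ge k(r_0)$.
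\end{epr}
\begin{pf}
The same recipe with the fibre $X_0$ gives an invariant metric $\hat g$ on $H$ which is $Cr_0$--close to the NK metric. Coexact eigenvalues are continuous under $C^0$ changes of the metric \cite{Dodziuk}. So by Lemma \ref{specH}, $\hat g$ has a gap independent of $r_0$.

Let $a_k$ be $G$--invariant coclosed eigenforms of $g_k$ of degree $p\le2$, with $\|a_k\|=1$ and eigenvalues $\mu_k\to\mu$. If $p=2$, assume that $\mu$ is not an eigenvalue on twisted functions on $\Sigma$, nor on sections of $\ell$. This holds for all $\mu$ near $12$. We claim that a subsequence converges, without loss of $L^2$--norm, to an invariant coclosed eigenform of $\hat g$. Orthonormal families then have orthonormal limits, and the proposition follows.

Away from $S$ the curvature is bounded, so the $a_k$ are locally bounded in $H^1$. A subsequence converges locally in $L^2$ to a circle--invariant form $a$ with $a,Da\in L^2$. Since $S$ has codimension $3$, smooth test forms can be approximated in $H^1$ by forms vanishing near $S$. So $a$ is a coclosed eigenform on all of $H$. It remains to exclude concentration along $S$.

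Let $\chi$ be a cutoff function equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$, where $2r_1<r_0$. The fibrewise form $\e\varpi$ has a closed extension $\tilde\varpi$ to the tubes. Near $O$ it is the $\ell$--valued horizontal extension. Near $\Sigma$ it is
$$\tilde\varpi=d\big((\zeta_S+\e\theta_L)/h\big)-d\zeta_S,\qquad h=1+\e/(2r).$$
The vertical part of $\tilde\varpi$ is $O(\e w^{-2})$, and the rest is $O(\e/w)$. Put $\varpi_k=\e^{-1/2}\chi\tilde\varpi$. Its $L^2$--norm is bounded above and below. The norms of $d\varpi_k$ and of the non--vertical part of $\varpi_k$ tend to $0$.

For $p=2$, let $f_k=\e^{-1}\int_Xa_k\wedge\varpi_k$ be the fibre integral. For $p<2$, put $f_k=0$. Fibre integration commutes with $d$, so $f_k$ is bounded in $H^1(S)$. We test the eigenvalue equation against $\phi\varpi_k$, for $\phi$ smooth on $S$. Since $\varpi$ is anti--self--dual, we get
$$\int_S\la df_k,d\phi\ra=\mu_k\int_Sf_k\phi+o(1).$$
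By the assumption on $\mu$, it follows that $f_k\to0$ in $L^2(S)$.

For the bundle metric, $D$ is the sum of its vertical part $D_X$, its horizontal part, and a bounded term given by the curvature of the connection. The first two anticommute, because the structure group acts by isometries. Hence $\|D_X\beta\|\le\|D\beta\|+C\|\beta\|$ for $\beta=\chi a_k$. Lemma \ref{alf}(1), applied on each fibre, gives
$$\|\chi a_k\|\le Cr_1\|D_X(\chi a_k)\|+C\|f_k\|\le Cr_1+C\|a_k\|_{L^2(r_1\le r\le2r_1)}+C\|f_k\| .$$
Letting first $k\to\infty$ and then $r_1\to0$ proves the claim.
\end{pf}

We can now finish the proof of Theorem \ref{surgery}. Fix $r_0$ so small that Lemma \ref{hodge} applies for large $k$. Consider the map
$$(u,v,c)\mapsto E\big(U_j+(u,v,f_u,V_u,c)\big)$$
on $G$--invariant closed forms of Sobolev class $H^{10}$. By (\ref{lin}) and Lemma \ref{hodge}(1), its derivative at $0$ has a uniformly bounded right inverse in $L^2$.

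The system $du=0$, $d(Tu)=d\chi$ is elliptic, and $\e^{-2}g_k$ has bounded geometry. So the right inverse has norm at most $\e^{-C}$ in $H^{10}$. The second derivative of the map is bounded by $\e^{-C}$ on a ball of radius $\e^{C}$. Here $C$ does not depend on $j$. By (\ref{formal}) with $j$ large, the contraction principle gives a solution of $E(U)=0$. It is smooth by elliptic regularity.

By Lemma \ref{hodge}(2) the form $\varphi_0+u$ is torsion--free, and Lemma \ref{cone} gives the NK structure. The cone is uniformly bi--Lipschitz to the cone over $g_k$, so the volume of its link is $O(\e)$.\hfill$\Box$

\section{The Configurations}

Let $n\ge1$ and $q\ge3$ be odd and coprime. Write $\Z_l$ for the group of $l$--th roots of unity in $\R+\R\qi$. Let $\mathcal D=\Z_{2q}\cup\Z_{2q}\qj$ be the binary dihedral group. Define a group $\Gamma=\Gamma^+\cup\Gamma^-$ of automorphisms of $H$ by
$$\Gamma^+=\Z_n\times\mathcal D\times\{1\},\qquad\Gamma^-=\Z_n\qj\times\qi\mathcal D\times\{\qj\}.$$
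We usually omit the third component.

A pair $(g,h)$ has a fixed point on $S^3$ if and only if $g$ and $h$ are conjugate. Thus $\Gamma^+$ acts freely on $S^3$. The odd elements with fixed points are the half--turns, for which $h=\pm\qi$ or $h\in\Z_{2q}\qk$. They generate $\Gamma$. The abelianization of $\Gamma^+$ is $\Z_n\times\Z_4$, and conjugation by an odd element inverts it.

The even transformations $\kappa_1=(\qi,\qi)$ and $\kappa_2=(\qj,\qj)$ of $Y$ normalize $\Gamma$. So do their lifts $(\qi,\qi,\qi)$ and $(\qj,\qj,1)$ to $H$. Let $G_0$ be the group of transformations of $Y$ generated by $\Gamma$, $\kappa_1$ and $\kappa_2$. It satisfies (S1). Put
$$c_1=1,\qquad c_2=\frac{1+\qj}{\sqrt2},\qquad\Sigma_i=\Sigma_+(c_i),\qquad\Sigma=\Gamma\Sigma_1\cup\Gamma\Sigma_2 .$$

We shall need the numbers $\la c_i,\gamma c_i\ra$ for odd $\gamma$. Up to a common sign, the odd elements are the pairs $(g,h)$ with
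$$g=e^{\pi\qi p/n}\qj,\qquad h=\qi e^{\pi\qi l/q}\quad\text{or}\quad h=-\qi e^{\pi\qi l/q}\qj,$$
where $p$ runs modulo $2n$ and $l$ runs over $q$ consecutive integers. We have $\la c,\gamma c\ra=\la c^{-1}hc,g\ra$, and $c_2^{-1}\qi c_2=\qk$. For the two kinds of $h$ we obtain, respectively,
\begin{equation}\label{inner}
\begin{aligned}
\la c_1,\gamma c_1\ra&=0&&\text{and}&\la c_1,\gamma c_1\ra&=\sin\Big(\frac{\pi l}q-\frac{\pi p}n\Big),\\
\la c_2,\gamma c_2\ra&=\cos\frac{\pi l}q\,\sin\frac{\pi p}n&&\text{and}&\la c_2,\gamma c_2\ra&=\sin\frac{\pi l}q\,\cos\frac{\pi p}n .
\end{aligned}
\end{equation}

\begin{elem}
The spheres $\gamma\Sigma_i$ are pairwise disjoint and do not meet $O$. Their union $\Sigma$ is $G_0$--invariant and nondegenerate.
\end{elem}
\begin{pf}
The group $\Gamma^+$ acts freely and $c_2\notin\Gamma^+c_1$. So spheres of the same sign are disjoint. By (\ref{meet}) it remains to check that $\la c_i,\gamma c_j\ra\ne\frac12$ for odd $\gamma$.

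For $i=j=1$ this holds because $nq$ is odd. For $i\neq j$, the product is $2^{-1/2}\sin\alpha$ with $\alpha\in\pi\Z/(nq)$, and the same reason applies. For $i=j=2$ we use that, for odd $m$, the non--zero numbers $2\sin(\pi l/m)$ and $2\cos(\pi l/m)$ are algebraic integers dividing $m$. If a product in (\ref{inner}) were $\frac12$, then $2$ would divide $nq$.

A point of $O_\sigma$ lying on a sphere would also lie on its image under $\sigma$. Hence $\Sigma\cap O=\emptyset$.

The point $c_1$ is fixed by $\kappa_1$ and $\kappa_2$. The point $c_2$ is fixed by $(1,\qj)\kappa_1$ and $\kappa_2$. So $\Sigma$ is $G_0$--invariant. These even elements act on $\nu\in S^2$ as the rotations by $\pi$ about $\qi$ and $\qj$, which leave no non--zero linear function invariant.
\end{pf}

Let $L$ be a line bundle on $Y^\circ$ with the charges required in (S4). The sphere $S^2\times\{b\}$ meets $\Sigma_\pm(c)$ exactly when $b$ lies on the boundary of the ball $B_c\subset S^3$ of radius $\pi/6$ about $c$. It meets $O$ only for $b$ in a set of codimension $2$. So the degree of $L$ on this sphere is
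\begin{equation}\label{degree}
\deg(b)=d(L)+\varsigma\cdot\#\{\text{centres }c\text{ of }\Sigma\text{ with }b\in B_c\},
\end{equation}
where $d(L)$ is an integer and $\varsigma=\pm1$. The sign is the same for $\Sigma_+$ and $\Sigma_-$, because an odd element reverses both the orientation of $S^2$ and the normal orientation of a horizontal curve. We define $d(L)$ in the same way for bundles with other charges, counting each centre with its charge.

\begin{elem}\label{bundle}
There are a bundle $L$ with $d(L)=1$ and a finite extension $G$ of $G_0$, containing $\Gamma$, such that $(G,\Gamma,\Sigma,L)$ are surgery data.
\end{elem}
\begin{pf}
All actions of odd elements on bundles are antilinear. Since $Y$ is simply connected, a $\Gamma$--equivariant bundle on $Y$ with $d=0$ is determined by a character of $\Gamma^+$. Every character occurs, because odd elements invert it.

For a line bundle $F$, let $\mathcal N(F)$ be the tensor product of its translates under $\Gamma$, the odd ones being conjugated. This bundle is $\Gamma$--equivariant. Let $\sigma=(\qj,\qi)$. The curve $\Sigma_1\cup\sigma\Sigma_2$ is null--homologous, so its complement carries a bundle $F$ with charge $1$ and $d(F)=0$. Then $L_1=\mathcal N(F)$ has charge $1$ along $\Sigma$.

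For $\gamma\in\Gamma^+$, let $F_\gamma$ be the bundle with $d=0$, charge $1$ along $\gamma\sigma\Sigma_2$ and charge $-1$ along $\sigma\Sigma_2$. The product of its $\Gamma^+$--translates extends to $Y$ and defines a character $\chi_\gamma$. This character depends multiplicatively on $\gamma$, and $\mathcal N(F_\gamma)=\chi_\gamma^2$.

Both $\kappa_i$ preserve $\Sigma_1$, and $\kappa_i\sigma\Sigma_2=\gamma_i\sigma\Sigma_2$, where $\gamma_1=(1,\pm\qj)$ and $\gamma_2=(1,-1)=\gamma_1^2$. Put $\chi=\chi_{\gamma_1}$, so that $\chi^4=1$. Then
$$\kappa_{1*}L_1\cong L_1\otimes\chi^2,\qquad\kappa_{2*}L_1\cong L_1 .$$
Characters of order dividing $4$ are inverted by $\kappa_1$ and fixed by $\kappa_2$. So the class of the $\Gamma$--bundle $L_1\otimes\chi$ is $G_0$--invariant.

The same is true of $\bigotimes_\sigma L_\sigma$, and of the bundle $L_0$ associated with $H\to Y$, which has $d=\pm1$. We take for $L$ the product of $L_1\otimes\chi$, of $\bigotimes_\sigma L_\sigma$, and of the power of $L_0$ which makes $d(L)=1$.

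Choose a $\Gamma$--invariant connection on $L$ whose curvature is preserved by the even and reversed by the odd elements of $G_0$. Since $Y^\circ$ is simply connected, every element of $G_0$ has a lift which normalizes $\Gamma$ and preserves the connection. Two such lifts differ by $\pm1$. They form the group $G$.

It remains to check (S5). Take a generic $b\in C_\sigma$. The centres $c$ with $b\in B_c$ are permuted freely by $\sigma$. Moreover $L_\sigma$ has degree $0$ on the nearby spheres $S^2\times\{b'\}$. By (\ref{degree}), $L\otimes L_\sigma^{-1}$ therefore has odd degree on $S^2\times\{b\}$. On this sphere $\sigma$ acts as a reflection. Hence the real part of the bundle over the equator is a M\"obius band.
\end{pf}

\section{Proof of Theorem \ref{main}}

Let $M=M_k$ be the manifold obtained from the data of Lemma \ref{bundle}, with $k$ a large multiple of $n$. By Theorem \ref{surgery} it is NK, and in particular spin. From now on $L$ stands for $L\otimes(\nu^*TS^2)^k$. Its number $d=1\pm2k$ is prime to $2n$.

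Let $S$ and $S'$ be components of $\Sigma\cup O$, and join them by a path in $Y^\circ$. The cylinder over this path can be closed by discs in the fibres $X_\pm$. We denote by $[S,S']$ the class of the resulting sphere in $M$.

\begin{epr}\label{homology}
$M$ is simply connected and has the integral homology of $\CP^3$. The group $H_2(M)$ is generated by $[O_\sigma,\Sigma_1]$.
\end{epr}
\begin{pf}
The manifold $Y^\circ$ is simply connected, and the circle contracts over $\Sigma$. So the complement in $M$ of the tubes around $O$ has fundamental group $\Gamma$. These tubes kill the half--turns, which generate $\Gamma$. Thus $\pi_1(M)=1$. The Euler characteristic is $\chi(\Sigma/\Gamma)=4$, so $b_3=2b_2-2$. It therefore suffices to show that $[O_\sigma,\Sigma_1]$ spans $H_2(M;\mathbb F)$ for every field $\mathbb F$.

{\it The bolts are null--homologous.} Along the equator of $O_\sigma$, the monodromy of the tube is isotopic to $\iota$. Hence twice the bolt vanishes. A circle of the end has order $2$ in $\pi_1(\partial X_-)=\Z_4$. So it bounds a disc $Z$ whose intersection number with the bolt is $2$ modulo $4$, and $Z-\iota Z$ is an odd multiple of the bolt. This cycle is homologous to the torus lying over a push--off of the equator. That torus bounds, since $Y^\circ$ is simply connected.

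It follows that $[S,S']$ does not depend on the choices made. It is additive, and
\begin{equation}\label{equiv}
[\gamma S,\gamma S']=\pm[S,S']\qquad\text{for }\gamma\in\Gamma^\pm .
\end{equation}

{\it Generators.} The quotient $S^3/\Gamma$ is a simply connected closed $3$--manifold. The fibres of $Y/\Gamma\to S^3/\Gamma$ are spheres, except over the circles $C_\sigma$, where they are discs. The Leray spectral sequence gives $H^2(Y/\Gamma;\mathbb F)=0$. The fibres of $M\to Y/\Gamma$ are circles over $Y^\circ$, points over $\Sigma$ and bolts over $O$. The Leray spectral sequence of this map shows that $H_2(M;\mathbb F)$ is spanned by the bolts and the classes $[S,S']$.

{\it Relations.} Let $Z$ be a compact oriented $3$--manifold mapped to $Y\setminus O$ transversally to $\Sigma$. Take a generic section of $L$ over $Z\setminus\Sigma$. After normalization, it gives a homology between the preimage of its zero set and its restriction over $\partial Z$.

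Apply this to $Z=S^2\times I$, where the path $I$ joins a generic point $b$ near $C_\sigma$ to a generic point $b'$ near $C_{\sigma'}$. Let $V$ be a small $\sigma$--invariant ball containing $b$. The cycle which arises at this end lies over $S^2\times V$, where $H_2$ is spanned by the bolt, by the same spectral sequences. We now count the ends of the zero set by (\ref{degree}). Put
$$Q(b)=\deg(b)\,O_\sigma-\varsigma\sum_{b\in B_c}\Sigma_\pm(c).$$
Then $Q(b)-Q(b')$ is a combination of components of total degree zero, and its class in $H_2(M;\mathbb F)$ vanishes. The spheres in the sum come in pairs $S,\sigma S$, and $[O_\sigma,S]+[O_\sigma,\sigma S]=0$ by (\ref{equiv}). Therefore
$$d\cdot[O_\sigma,O_{\sigma'}]=0 .$$

On the other hand, $\gamma\mapsto[O_\sigma,\gamma O_\sigma]$ is a homomorphism on $\Gamma^+$, so it is killed by $4n$. Its value at $\sigma'\sigma$ is $2[O_\sigma,O_{\sigma'}]$. Since $d$ is prime to $2n$, all the classes $[O_\sigma,O_{\sigma'}]$ vanish. By (\ref{equiv}), $H_2(M;\mathbb F)$ is then spanned by $[O_\sigma,\Sigma_1]$ and $[O_\sigma,\Sigma_2]$.

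Finally, $\{\qi\}\times S^3$ is $\Gamma$--invariant. Remove from it thin neighbourhoods of the circles $C_\sigma$, and let $Z$ be the quotient by $\Gamma$. It meets the image of each $\Sigma_i$ once, with the same sign. We repeat the argument with the plane bundle $L/\Gamma$. The boundary cycles lie in $X_-$--bundles over circles, whose $H_2$ is spanned by bolts. We obtain $[O_\sigma,\Sigma_1]+[O_\sigma,\Sigma_2]=0$.
\end{pf}

Put $\mathbf 1(c,c')=1$ if $\la c,c'\ra>\frac12$, and $\mathbf 1(c,c')=0$ otherwise. Define
$$N_{ij}=\sum_{\gamma\in\Gamma^-}\mathbf 1(c_i,\gamma c_j)=N_{ji},\qquad I_i=\sum_{\text{half--turns }\sigma}\mathbf 1(c_i,\sigma c_i),$$
and put $\Delta N=N_{11}-N_{22}$ and $\Delta I=I_1-I_2$.

\begin{epr}\label{numbers}
For a suitable generator $x$ of $H^2(M;\Z)$ and a sign $\epsilon=\pm1$,
$$x^3=\epsilon(4\Delta N-2\Delta I),\qquad p_1x=\epsilon(4\Delta N+4\Delta I).$$
\end{epr}
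\begin{pf}
Let $\theta$ be the connection of $L$, now normalized to have period $1$, and let $F=d\theta$. Put $\mu_1=1$ and $\mu_2=-1$. The cycle
$$Z=\sum_j\mu_j\Big(\sum_{\gamma\in\Gamma^+}\gamma\Sigma_j-\sum_{\gamma\in\Gamma^-}\gamma\Sigma_j\Big)$$
bounds in $Y$. So $Y^\circ$ carries a closed $\Gamma$--invariant $2$--form $A$ whose fluxes through the normal spheres are the coefficients of $Z$. We may assume that $A$ is pulled back from $O$ near $O$. We may also assume that $A-\mu_iF$ is pulled back from $\Sigma_i$ near $\Sigma_i$.

Let $f$ be a function supported in these neighbourhoods of $\Sigma$ and equal to $\pm\mu_i$ near $\gamma\Sigma_i$ for $\gamma\in\Gamma^\pm$. Then $A-d(f\theta)$ is a smooth closed form on $M$. Its integral over $[O_\sigma,\Sigma_1]$ is $\pm1$, so it represents a generator $x$.

Let $A_i$ and $F_i$ be the integrals of $A$ and $F$ over $\Sigma_+(c)$, for $c$ near $c_i$. Then $x(\Sigma_i)=A_i-\mu_iF_i$. On the normal sphere bundle of $\Sigma_i$ we have $\int F^2=2F_i$. Hence
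\begin{equation}\label{cube}
x^3=3\int_{Y/\Gamma}df\wedge(A-fF)^2=-\sum_i\big(3x(\Sigma_i)+2\mu_iF_i\big)=-\sum_i(3A_i-\mu_iF_i).
\end{equation}

Outside the tubes, $TM$ is the sum of the pull--back of $TY$ and a flat line bundle. Use a connection on $TY$ which is pulled back from $\Sigma\cup O$ near this surface. The resulting Pontryagin form has zero product with $A-d(f\theta)$. Extend the connection over the tubes so that it preserves the forms $\omega_a$ on each fibre. A fibre $X$ then contributes $-2\chi(X)$, by the Gauss--Bonnet theorem. Since $\chi(X_+)=1$ and $\chi(X_-)=2$,
\begin{equation}\label{pont}
p_1x=-2\big(x(\Sigma_1)+x(\Sigma_2)+2\,x(O/\Gamma)\big).
\end{equation}

It remains to compute the periods. The spheres $\Sigma_+(c)$ are the fibres of the map $(\nu,b)\mapsto be^{-\pi\nu/6}$. This map embeds $\Sigma_-(c')$ onto $\{\la c,c'\ra=\frac12\}$, and $O_\sigma$ onto $\{\la c,\sigma c\ra=\frac12\}$. Let $\Phi$ be a closed $2$--form on $Y^\circ$, with fluxes $m(c')$ at $\Sigma_-(c')$ and $m_\sigma$ at $O_\sigma$. By Stokes' theorem,
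\begin{equation}\label{jump}
\int_{\Sigma_+(c)}\Phi=\Phi_0+\epsilon\sum_{c'}m(c')\,\mathbf 1(c,c')+\epsilon'\sum_\sigma m_\sigma\mathbf 1(c,\sigma c),
\end{equation}
with a constant $\Phi_0$ and universal signs $\epsilon,\epsilon'$.

We claim that $\epsilon'=\epsilon$. Let $c_s$ enter the region $\la c,\sigma c\ra>\frac12$ transversally at $s=0$. Then it also enters $\la c,\sigma c_0\ra>\frac12$. Near the crossing point write $Y=O_\sigma\times\R^3$, with $\sigma=(1,-1)$. The tangent plane of $\Sigma_+(c_0)$ is a complex line which is not $\sigma$--invariant. So $\Sigma_+(c_s)$ is locally a positively oriented graph $y=\phi_s$, and $\sigma\Sigma_+(c_0)$ is the graph of $-\phi_0$. The signs $\epsilon'$ and $\epsilon$ are the local degrees of $\phi_s$ and of $\phi_s+\phi_0$, viewed as maps on $\R\times O_\sigma$. These degrees are equal.

Next, the constant $A_0$ vanishes. Indeed, by the invariance of $A$, the same constant occurs in the analogous formula for $\Sigma_-(c)$. The cycle $\Sigma_+(c)+\Sigma_-(c)$ bounds the chain $\{(\nu,ce^{s\nu})\ |\ |s|\le\pi/6\}$. This chain misses $\Sigma_\pm(c')$ whenever $\la c,c'\ra<\frac12$. So the sum of the two formulas has no constant term.

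From (\ref{jump}) we now read off
$$A_1+A_2=-\epsilon\Delta N,\qquad F_1-F_2=\epsilon(\Delta N-2\Delta I).$$

Finally, let $\Phi_\sigma$ be a closed form on $Y\setminus O_\sigma$ with flux $1$ and $\sigma^*\Phi_\sigma=-\Phi_\sigma$. The linking number of two surfaces in a $5$--manifold is skew--symmetric. Therefore
$$\int_{O_\sigma}A=-\int_Z\Phi_\sigma=-2\epsilon\sum_j\sum_{\gamma\in\Gamma^+}\mu_j\,\mathbf 1(\gamma c_j,\sigma\gamma c_j).$$
The covering $O\to O/\Gamma$ has degree $|\Gamma^+|$. Summing over $\sigma$ gives $x(O/\Gamma)=-2\epsilon\Delta I$. Substitution in (\ref{cube}) and (\ref{pont}) completes the proof.
\end{pf}

By (\ref{inner}) we have $N_{11}=I_1$. Put $\alpha=\frac12(N_{22}-I_2)$ and $\beta=I_2-I_1$. After possibly changing the sign of $x$, Proposition \ref{numbers} reads
\begin{equation}\label{final}
x^3=8\alpha+2\beta,\qquad p_1x=4x^3-24\alpha .
\end{equation}
With $p$ running modulo $2n$, formula (\ref{inner}) gives
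\begin{align*}
I_1&=\#\{l\in\Z\ |\ nq/6<l<5nq/6\},\\
I_2&=\#\{l\in\Z\ |\ n/6<l<5n/6\}+\sum_{0<l<q}\#\Big\{p\ \Big|\ \sin\frac{\pi l}q\cos\frac{\pi p}n>\frac12\Big\},\\
\alpha&=\sum_{0<l<q/2}\#\Big\{p\ \Big|\ \cos\frac{\pi l}q\sin\frac{\pi p}n>\frac12\Big\}.
\end{align*}
These numbers do not depend on $k$. By Wall's theorem \cite{Wall}, neither does the diffeomorphism type of $M$. The metrics have $\Ric=5g$ and their volumes tend to zero. So $M$ carries infinitely many pairwise non--homothetic NK structures.

For part (1), take $q=3$ and $n=6s+1$ with $s\ge0$. Let $\vartheta=\arccos(1/\sqrt3)$. Then
$$\alpha=0,\qquad I_1=12s+2,\qquad I_2=4s+4\lfloor n\vartheta/\pi\rfloor+2 .$$
Thus $p_1=4x^2$, and $M$ is diffeomorphic to $P_N$ with
$$N=8\big(2s-\lfloor(6s+1)\vartheta/\pi\rfloor\big).$$
The bracket vanishes for $s=0$. Since $\pi/6<\vartheta<\pi/3$, it increases by $0$ or $1$ at each step and tends to infinity. Hence every multiple of $8$ occurs.

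For part (2), take $q=5$ and $n=6s+1$ with $s$ a large multiple of $5$. Then $I_1=20s+4$. The four terms of the sum in $I_2$ are odd and equal in pairs. So $\beta$ is divisible by $4$. The number $\alpha$ is even, because $p\mapsto n-p$ has no fixed point.

Both $\cos(\pi/5)$ and $\sin(2\pi/5)$ exceed $1/\sqrt2$. Hence $\alpha\ge n/2-1$ and $\beta\ge-5n/3-O(1)$. By (\ref{final}), $N=x^3$ is a multiple of $8$ which tends to infinity with $n$. Moreover $p_1x$ differs from $4N$ by a non--zero multiple of $48$.

Two simply connected spin $6$--manifolds with the same torsion--free cohomology ring are homotopy equivalent if their Pontryagin classes agree modulo $48$, see \cite{Zhubr,OV}. So $M$ is homotopy equivalent to $P_N$. It is not homeomorphic to $P_N$, because $p_1\neq4x^2$ and rational Pontryagin classes are topological invariants. This proves Theorem \ref{main}.\hfill$\Box$

\end{document}
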